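# Min-max values of the abelian Higgs and Ginzburg–Landau energies converge to the codimension-two Almgren–Pitts widths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parise, Pigati and Stern proved that the one- and two-parameter min-max values of the self-dual U(1) Yang–Mills–Higgs energies are asymptotically bounded below by the Almgren–Pitts widths of integral (n−2)-cycles. They conjectured equality. We prove this conjecture on every closed connected oriented manifold of dimension n ≥ 3. More generally, we prove equality for every homotopy class of families and for the whole cup-power spectrum. We obtain the corresponding equalities for the Ginzburg–Landau energies, with and without magnetic field.

## 1. Introduction

Let $(M^n,g)$ be closed, connected and oriented, with $n\ge3$, and put $k=n-2$. Let $L\to M$ be a Hermitian line bundle with a smooth metric connection $D_0$ of curvature $F_0$. For $(u,A)\in\mathcal C:=W^{1,2}(M;L)\times W^{1,2}(M;T^*M)$, write $D_A=D_0-iA$ and $F_A=F_0+dA$. We consider the energies

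$$\mathcal E^{\rm sd}_\varepsilon(u,A)=\frac1{2\pi}\int_M |D_Au|^2+\varepsilon^2|F_A|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2},$$

$$\mathcal E^{\rm mag}_\varepsilon(u,A)=\frac1{\pi|\log\varepsilon|}\int_M \frac{|D_Au|^2}2+\frac{|F_A|^2}2+\frac{(1-|u|^2)^2}{4\varepsilon^2},$$

$$\mathcal E^{\rm GL}_\varepsilon(u)=\frac1{\pi|\log\varepsilon|}\int_M \frac{|D_0u|^2}2+\frac{(1-|u|^2)^2}{4\varepsilon^2}.$$

Let $\mathcal Z$ be the space of integral $k$-cycles Poincaré dual to $c_1(L)$. It carries the mass $\mathbf M$ and the flat distance $\mathcal F(T-T')=\inf\{\mathbf M(G):G\text{ integral},\ \partial G=T-T'\}$. All three energies Γ-converge to $\mathbf M$ on $\mathcal Z$ [JS, ABO2, PPS, CDO]. This gives convergence of minima, but not of min-max values.

### Previous results

In codimension one, Guaraco [Gu] and Gaspar–Guaraco [GG] bounded the Allen–Cahn min-max values below by the Almgren–Pitts widths. Dey [De] proved equality.

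In codimension two, the best general result is [PPS, Theorem 1.3]. For the trivial bundle and classes in $\pi_1$ or $\pi_2$, it bounds the lower limit of the min-max values of $\mathcal E^{\rm sd}_\varepsilon$ from below by the Almgren–Pitts width. Directly after that theorem, the authors conjecture equality. They also leave open the lower bound for families with more parameters.

Shibata [Sh] recently studied the higher min-max values in dimension four. He obtained upper bounds from special families, built from holomorphic foliations and Seiberg–Witten moduli spaces. He notes that the known comparison does not identify this spectrum with that of integral cycles.

For $\mathcal E^{\rm GL}_\varepsilon$, Stern [St3] proved that the two-parameter min-max values are bounded above and away from zero. He suggested in [St1, §2] that the energy barriers between homotopy classes of maps $M\to S^1$ are governed by Almgren's widths. In [St2] he proved a lower bound of this kind for the related $p$-energies.

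### New results

Let $\Gamma\cong S^1\times H^1(M;\mathbb Z)$ be the group of maps $\gamma:M\to S^1$ for which the form $j(\gamma)=-i\bar\gamma\,d\gamma$ is harmonic. It acts on $\mathcal C$ by $\gamma\cdot(u,A)=(\gamma u,A+j(\gamma))$.

A *type* $\tau=(X,Y,P,s)$ consists of a finite polyhedral pair $(X,Y)$, a principal $\Gamma$-bundle $P\to X$, and a section $s$ of $P$ over $Y$. The set $Y$ may be empty. If it is not, we assume that $L$ is trivial and $D_0=d$.

A *family of type $\tau$* is a continuous equivariant map $U:P\to\mathcal C$ with $U\circ s=(1,0)$. For $\bullet\in\{\rm sd,mag\}$, put

$$c^\bullet_\varepsilon(\tau)=\inf_U\sup_P\ \mathcal E^\bullet_\varepsilon\circ U.$$

Every family in the gauge quotient of $\{u\not\equiv0\}$ arises in this way: take for $P$ the bundle of representatives with $d^*A=0$. The two basic constructions of [PS, PPS] have $P$ trivial. They are discs with boundary values $(y,0)$, $y\in S^1$, and paths from $(1,0)$ to $\gamma\cdot(1,0)$.

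In §2 we construct a canonical universal $\Gamma$-bundle over $\mathcal Z$. Pulling it back assigns a type to each flat-continuous map $\Phi:(X,Y)\to(\mathcal Z,0)$. The maps of a given type form exactly one homotopy class. Its width is

$$\mathbf W(\tau)=\inf_{\Phi\text{ of type }\tau}\ \sup_X\mathbf M\circ\Phi .$$

For a cubical pair $(X,Y)$ there is also the discrete Almgren–Pitts width

$$\mathbf W^*(\tau)=\lim_{\delta\to0}\inf_\phi\max\mathbf M\circ\phi .$$

Here $\phi$ maps the vertices of a subdivision of $X$ to $\mathcal Z$ and vanishes on $Y$. Its values at adjacent vertices differ by less than $\delta$ in mass, and its Almgren extension has type $\tau$. Recall that this extension is flat-continuous and vanishes on $Y$. Its flat oscillation on each cell tends to zero with $\delta$, uniformly in the subdivision [Al, Pi].

**Theorem A.** *For every type $\tau$,*

$$\lim_{\varepsilon\to0}c^{\rm sd}_\varepsilon(\tau)=\lim_{\varepsilon\to0}c^{\rm mag}_\varepsilon(\tau)=\mathbf W(\tau).$$

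*The limits are the same if families are required to be continuous in $C^\infty$, or in any intermediate topology. For cubical pairs, $\mathbf W(\tau)=\mathbf W^*(\tau)$.*

Taking $X$ to be an interval or a square and $Y=\partial X$ proves the conjecture of [PPS]. In particular, the stationary integral varifolds produced by the min-max construction of Pigati and Stern [PS] have mass exactly the Almgren–Pitts width.

Evaluation at a point of $M$ is a homomorphism $\Gamma\to S^1$. Let $\lambda(\tau)\in H^2(X;\mathbb Z)$ be the Chern class of the associated circle bundle. Define $\omega_m$ and $c^\bullet_{\varepsilon,m}$ as the infima of $\mathbf W(\tau)$ and $c^\bullet_\varepsilon(\tau)$ over all types with $Y=\emptyset$ and $\lambda(\tau)^m\ne0$. Thus $(\omega_m)$ is the volume spectrum of integral codimension-two cycles. The values $c^{\rm sd}_{\varepsilon,m}$ form the abelian Higgs spectrum, studied for $n=4$ in [Sh].

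**Theorem B.** *For every $m\ge1$, $\ \lim_{\varepsilon\to0}c^{\rm sd}_{\varepsilon,m}=\lim_{\varepsilon\to0}c^{\rm mag}_{\varepsilon,m}=\omega_m$.*

For $\mathcal E^{\rm GL}_\varepsilon$ we use only the constant gauge transformations. Let $Q\to X$ be a principal circle bundle, and let $u_Y:Q|_Y\to\Gamma$ be continuous and equivariant. These data define a type $\tau$, with $P=\Gamma\times_{S^1}Q$ and $s(y)=u_Y(p)^{-1}p$ for $p\in Q_y$.

**Theorem C.** *Let $c^{\rm GL}_\varepsilon$ be the infimum of $\sup_Q\mathcal E^{\rm GL}_\varepsilon\circ u$ over continuous $S^1$-equivariant maps $u:Q\to W^{1,2}(M;L)$ extending $u_Y$. Then $c^{\rm GL}_\varepsilon\to\mathbf W(\tau)$ as $\varepsilon\to0$.*

This determines the leading term of Stern's two-parameter min-max energy. It also determines the leading term of the barrier between $1$ and any $\gamma\in\Gamma$, confirming the suggestion in [St1].

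### Method

We start from an idea of Canevari, Dipasquale and Orlandi [CDO, §2.1.3], which builds on [PPS, §3]. They normalise the modulus of $u$, remove the exact part of its pre-Jacobian, and reduce the harmonic part modulo a lattice. What remains converges to a singular unit section, which identifies the homology class of the limiting cycle. We make this operation continuous and $\Gamma$-equivariant, so that it identifies the homotopy class of an entire family (§§2–3).

The upper bound requires recovery sequences that depend continuously on the cycle. The obstacles are multiplicity, singularities and concentration of mass. In §4 we replace any family, at arbitrarily small cost, by a uniformly controlled family of multiplicity-one cycles. For these, an explicit formula in terms of the same unit sections has the sharp energy (§5).

## 2. The universal bundle over the space of cycles

We identify currents of dimension $n-i$ with distributional $i$-forms, choosing signs so that $\partial$ corresponds to $d$. Let $H$ be the harmonic projection, $\mathsf G$ the Green operator of $dd^*+d^*d$, and $K=d^*\mathsf G$. Then

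$$\mathrm{id}=dK+Kd+H.$$

The operator $K$ is pseudodifferential of order $-1$. Its kernel is smooth off the diagonal and is $O(\operatorname{dist}^{1-n})$. In normal coordinates it equals the Euclidean kernel up to $o(\operatorname{dist}^{1-n})$. Fix $1<q<n/(n-1)$. Then $K$ maps $W^{-1,q}$ boundedly to $L^q$, and measures embed compactly in $W^{-1,q}$.

Set
$$j(u,A)=\langle D_Au,iu\rangle,\qquad J(u,A)=\tfrac1{2\pi}\big(dj(u,A)+F_A\big).$$
We omit $A$ when it is zero. Define

$$\mathcal H=\{w\in W^{1,1}(M;L):\ |w|=1,\ d^*j(w)=0,\ Jw\in\mathcal Z\},$$

with distance $\|w-w'\|_{L^2}+\mathcal F(Jw-Jw')$. For $w\in\mathcal H$,

$$D_0w=i\,j(w)w,\qquad j(w)=K(2\pi Jw-F_0)+\xi(w),\qquad \xi(w):=Hj(w).\tag{1}$$

**Lemma 1.**

(a) *The map $J:\mathcal H\to\mathcal Z$ is onto, and its fibres are the $\Gamma$-orbits.*

(b) *For $w\in\mathcal H$ and $T\in\mathcal Z$ there is $w'\in J^{-1}(T)$ with $\|w-w'\|_{L^2}^2+|\xi(w)-\xi(w')|\le C\mathcal F(Jw-T)$.*

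(c) *There is $c_0>0$ such that every $v\in L^2(M;L)$ at $L^2$-distance less than $c_0$ from $J^{-1}(T)$ has a unique nearest point $\pi_T(v)$ in that fibre. This point is continuous in $(T,v)$ and equivariant in $v$. Moreover, $\xi$ is continuous on $\mathcal H$.*

(d) *The map $J$ is a principal $\Gamma$-bundle with weakly contractible total space.*

*Proof.* We use a version of the solid-angle construction; compare [ABO1]. For an integral $(n-1)$-current $G$, put $\gamma_G=e^{-2\pi iKG}$. The function $KG$ satisfies
$$d(KG)=G-a,\qquad a=K\partial G+HG\in L^q.$$
It is therefore a $BV$ function with no Cantor part and with integer jumps. The chain rule gives $\gamma_G\in W^{1,q}(M;S^1)$ and $j(\gamma_G)=2\pi a$. Hence, for $w\in\mathcal H$, we have $\gamma_Gw\in\mathcal H$ and

$$J(\gamma_Gw)=Jw+\partial G,\qquad \xi(\gamma_Gw)=\xi(w)+2\pi HG,\qquad\|\gamma_G-1\|_{L^1}\le C\mathbf M(G).\tag{2}$$

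This proves (b).

Let $\sigma$ be a smooth section transverse to zero. Then $u_0=\sigma/|\sigma|$ lies in $W^{1,q}$, and $Ju_0$ is the zero cycle of $\sigma$ [CDO, §1]. So $w_0=e^{-iKj(u_0)}u_0$ belongs to $\mathcal H$, and (2) gives surjectivity. If $Jw=Jw'$, then $j(w'/w)$ is closed and coclosed, so $w'/w\in\Gamma$. This proves (a).

Let $\gamma\in\Gamma$ be nonconstant, and put $\xi=j(\gamma)$. Then $0=\int\langle d\gamma,\xi\rangle=i\int\gamma|\xi|^2$, so
$$\|\xi\|_{L^2}^2\le\|\xi\|_{L^\infty}^2\|1-\gamma\|_{L^1}.$$
The space of harmonic forms is finite-dimensional, so $\|1-\gamma\|_{L^2}\ge c>0$. Each fibre is therefore a union of circles $S^1w$ at mutual distance at least $c$.

Take $c_0<\min(c/2,\operatorname{vol}(M)^{1/2})$. If $\|v-w\|_{L^2}<c_0$, the unique nearest point is $\frac{(v,w)}{|(v,w)|}w$, where $(\cdot,\cdot)$ is the Hermitian $L^2$ product. This formula and (b) give continuity of $\pi_T(v)$, and equivariance is clear. If $w_i\to w$ in $\mathcal H$, then $w_i$ eventually lies on the same circle as the point that (b) supplies over $Jw_i$. Hence $\xi(w_i)\to\xi(w)$. This proves (c).

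The maps $T\mapsto\pi_T(w)$ are local sections, and the $L^2$ topology on $\Gamma$ is its Lie group topology. So $J$ is a principal bundle. By Almgren's theorem [Al], $\mathcal Z$ is path connected and $\pi_i(\mathcal Z)\cong H_{k+i}(M;\mathbb Z)$ for $i\geq1$. These groups are finitely generated, abelian, and abstractly isomorphic to $\pi_{i-1}(\Gamma)$. It therefore suffices to show that the connecting maps $\pi_i(\mathcal Z)\to\pi_{i-1}(\Gamma)$ are onto for $i=1,2$.

If $V$ is an integral $n$-current with mean value $\bar V$, then $\gamma_{\partial V}=e^{2\pi i\bar V}$. Together with (2), this shows that $G\mapsto\gamma_Gw_0$ is continuous for the flat topology on chains.

For $i=1$, represent a given class in $H_{n-1}(M;\mathbb Z)$ by a smooth hypersurface $S$. Let $G_t$ run through the sublevel sets of a Morse function on $S$. Then $\gamma_{G_t}w_0$ lifts a loop in $\mathcal Z$ and ends at $\gamma_Sw_0$, where $j(\gamma_S)=2\pi HS$. Every component of $\Gamma$ is obtained in this way.

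For $i=2$, take a generic piecewise linear map $(f_1,f_2):M\to(0,1)^2$. Put $V_t=\{f_1<t\}$ and $G_{t,t'}=(\partial V_t)\llcorner\{f_2<t'\}$. Then $\gamma_{G_{t,t'}}=1$ on three sides of the unit square. On the fourth side it equals $e^{2\pi i\bar V_t}$, which generates $\pi_1(\Gamma)$. ∎

The families in this proof are the standard sweepouts of $S$ and $M$. So the connecting maps agree with Almgren's isomorphisms up to sign. The sign does not affect widths, since $T\mapsto-T$ preserves mass.

We say that a continuous map $\Phi:(X,Y)\to(\mathcal Z,0)$ *has type $\tau$* if it is covered by a continuous equivariant map $w:P\to\mathcal H$ with $w\circ s=1$. By (d), isomorphism classes of types over $(X,Y)$ correspond bijectively to homotopy classes. From now on, $x\in X$ denotes the base point of $p\in P$.

**Lemma 2.** *Let $\Psi:(X,Y)\to(\mathcal Z,0)$ be continuous. Suppose that $v:P\to L^2(M;L)$ is continuous and equivariant, that $v\circ s=1$, and that $\operatorname{dist}(v_p,J^{-1}\Psi(x))<c_0$ for all $p$. Then $\Psi$ has type $\tau$. In particular, there is $c_1>0$ such that two maps at uniform flat distance less than $c_1$ have the same type.*

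*Proof.* The required lift is $p\mapsto\pi_{\Psi(x)}(v_p)$. The last statement follows from Lemma 1(b). ∎

## 3. Equivariant gauge fixing

We use the following compactness theorem.

**Theorem** ([CDO, Theorem A(i)] for mag; [PPS, Theorem 1.2(i)] for sd). *Suppose $\varepsilon_i\to0$, $|u_i|\le1$ and $\mathcal E^\bullet_{\varepsilon_i}(u_i,A_i)\le\Lambda$. Then a subsequence of $J(u_i,A_i)$ converges in $W^{-1,q}$ to some $T\in\mathcal Z$ with $\mathbf M(T)\le\Lambda$.*

In [PPS] this is stated for smooth pairs and weak convergence. It extends to $\mathcal C$ by smooth approximation. The convergence holds in $W^{-1,q}$ because in that case $\|J(u,A)\|_{L^1}\le\mathcal E^{\rm sd}_\varepsilon(u,A)$.

Fix a smooth positive function $\psi$ on $[0,\infty)$, constant near $0$, with $t\psi(t)\le1$ and with equality for $t\ge1/2$. For $(u,A)\in\mathcal C$, define

$$v=\psi(|u|)u,\qquad b=j(v,A)+A=j(v)+(1-|v|^2)A,$$

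$$\Theta(u,A)=e^{-iKb}\,v,\qquad \hat J(u,A)=J(v,A)=\tfrac1{2\pi}(db+F_0).$$

The map $(u,A)\mapsto b\in L^2$ is continuous. Hence so are $\Theta:\mathcal C\to L^2$ and $\hat J:\mathcal C\to W^{-1,q}$. An element $\gamma\in\Gamma$ adds the harmonic form $j(\gamma)$ to $b$, and $K$ annihilates harmonic forms. So $\Theta$ is equivariant and $\hat J$ is invariant. On the trivial bundle with $D_0=d$, we have $\Theta(1,A)=1$ and $\hat J(1,A)=0$ for every $A$.

**Lemma 3.** *For $\Lambda,\delta>0$ there is $\varepsilon_0>0$ with the following property. If $\varepsilon<\varepsilon_0$ and $\mathcal E^\bullet_\varepsilon(u,A)\le\Lambda$, then some $w\in\mathcal H$ satisfies*

$$\mathbf M(Jw)\le\Lambda,\qquad\|\Theta(u,A)-w\|_{L^2}+\|\hat J(u,A)-Jw\|_{W^{-1,q}}<\delta .$$

*Proof.* Suppose there is a sequence of counterexamples with $\varepsilon\to0$. We omit the index and pass to subsequences freely.

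Replacing $u$ by $u/\max(1,|u|)$ leaves $v$ unchanged and does not increase the energy. So we may assume $|u|\le1$. The conclusion is $\Gamma$-invariant, and $j(\Gamma)$ is a full lattice in the harmonic one-forms. So we may also assume that $Hb$ converges to some $\xi$. By the compactness theorem, $J(u,A)\to T\in\mathcal Z$ with $\mathbf M(T)\le\Lambda$.

Put $E=(1-|u|^2)|D_Au|$. For both energies,
$$\|1-|u|^2\|_{L^2}\le C\varepsilon|\log\varepsilon|^{1/2},\qquad\|D_Au\|_{L^2}\le C|\log\varepsilon|^{1/2}.$$
Since $|u|\le1$ and $q<2$, Hölder's inequality gives $E\to0$ in $L^q$. Moreover,

$$|j(v,A)-j(u,A)|+|D_Av-i\,j(v,A)v|\le CE.\tag{3}$$

Indeed, where $|u|\ge1/2$ the second term vanishes and $j(v,A)=j(u,A)/|u|^2$. Elsewhere both terms are at most $C|D_Au|$.

By (3), $\hat J\to T$ in $W^{-1,q}$. Hence
$$b':=b-dKb=K(2\pi\hat J-F_0)+Hb$$
converges in $L^q$ to $b_*=K(2\pi T-F_0)+\xi$. Again by (3), $|D_0\Theta-ib'\Theta|\le CE$. So $\Theta$ is bounded in $W^{1,q}\cap L^\infty$. It converges in $L^2$ to a unit section $w$ with $D_0w=ib_*w$. Then $w\in\mathcal H$ and $Jw=T$, a contradiction. ∎

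## 4. Interpolation by regular families

Write $\mathscr H^k$ for Hausdorff measure. A continuous map $\Psi:X\to\mathcal Z$ is *regular* if there are nonempty compact sets $S_x\subset M$ with the following properties, where $\varrho_x=\operatorname{dist}(\cdot,S_x)$.

- **(R1)** $\|\Psi(x)\|=\mathscr H^k\llcorner S_x$, and $x\mapsto S_x$ is continuous in the Hausdorff distance.
- **(R2)** There is $C$ such that, for all $x$, all balls $B_r$ and all $0<t\le r$,
$$\mathscr H^k(S_x\cap B_r)\le Cr^k,\qquad\operatorname{vol}(\{\varrho_x\le t\}\cap B_r)\le Cr^kt^2.$$
- **(R3)** For each $x$ there is a compact $\mathscr H^k$-null set $S'_x\subset S_x$ as follows. Near any point of $S_x\setminus S'_x$, the sets $S_{x'}$ with $x'$ close to $x$ are $k$-dimensional $C^2$ graphs. They converge in $C^2$ to $S_x$ as $x'\to x$.

A map from $X\subset\mathbb R^\ell$ to a metric space, not necessarily continuous, is *$\delta$-fine* if there is $h>0$ such that points at distance less than $h$ have images at distance less than $\delta$.

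**Proposition 4.** *Given $\ell\in\mathbb N$ and $\Lambda,\eta>0$, there is $\delta>0$ with the following property. Let $Y\subset X\subset\mathbb R^\ell$ be compact. Let $x\mapsto T_x\in\mathcal Z$ be $\delta$-fine, with $\mathbf M(T_x)\le\Lambda$ on $X$ and $T_x=0$ on $Y$. Then there is a regular $\Psi:X\to\mathcal Z$ such that*

$$\mathbf M(\Psi(x))\le\Lambda+\eta,\qquad\mathcal F(\Psi(x)-T_x)\le\eta\qquad\text{for all }x .$$

*On a neighbourhood of $Y$, $\Psi$ vanishes and the sets $S_x$ have uniformly bounded finite cardinality.*

No assumption is made about concentration of mass, and $\delta$ does not depend on $X$.

The plan is to arrange that, near each parameter, the cycle changes in at most $\ell$ small balls. This kind of localisation goes back to Almgren and Pitts; see also [GL]. We then collapse those balls by maps with Lipschitz constant close to one, which makes the changes invisible. Compositions of radial contractions also appear, for a different purpose, in [Wu].

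*Proof.* By Nash's embedding theorem and analytic approximation, $M$ embeds as a real analytic submanifold of some $\mathbb R^\nu$, with induced metric arbitrarily close to $g$ in $C^0$. Regularity does not depend on the metric, so we may assume that $g$ is the induced metric. Let $\Pi$ be the nearest-point retraction of a tubular neighbourhood onto $M$. For the standard properties of subanalytic sets used below, see [DM].

Call an integral $i$-current *tame* if its support lies in a compact subanalytic set of dimension at most $i$. Tameness is preserved by sums and by Lipschitz subanalytic maps. For almost every small radius, it is also preserved by restriction to a geodesic ball and by slicing with its boundary. We need two further facts.

- Every cycle in $\mathcal Z$ is a flat limit of tame cycles, with convergence of masses. To see this, apply polyhedral approximation [Fe, 4.2.20] in $\mathbb R^\nu$, close up the small boundary with the deformation theorem, and push forward by $\Pi$.
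- A tame cycle that bounds a current of mass less than $\delta$ bounds a tame current of mass at most $C\delta$. To see this, apply the deformation theorem [Fe, 4.2.9] to the filling, on a very fine grid, and push forward by $\Pi$. The polyhedral part is tame. So is the homotopy chain of the boundary, because the radial projections are semialgebraic.

**Constants.** Choose $\kappa>0$ and then $R>0$ small in terms of $\ell,\Lambda,\eta$, with $(1+2\kappa)^\ell\le2$ and $R$ below the injectivity radius. Define $r$ by $\log(R/6r)=2/\kappa$. Let $z_1,\dots,z_N$ be a maximal $r/2$-separated set in $M$. The number $\delta$ is chosen last. In Steps 2 and 3, $C$ may depend on $M,\ell,\Lambda,r$, but not on $X$ or $\delta$.

**Step 1: dominating measures.** Let $\mathcal K$ be the set of pairs $(T,\mu)$, where $T\in\mathcal Z$ and $\mu$ is a measure with $\|T\|\le\mu$ and $\mu(M)\le\Lambda$. It is compact for the sum of the flat distance and the bounded Lipschitz distance of measures.

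First redefine $T_x=0$ for $x$ close to $Y$. This changes $T_x$ by less than $\delta$, and the new map is $3\delta$-fine. Take a partition of unity $(t_a)$ on $X$ with sufficiently small supports, at most $\ell+1$ of which meet at any point. Choose $x_a\in\operatorname{spt}t_a$ and put
$$\bar\mu_x=\sum_at_a(x)\|T_{x_a}\|.$$
This measure depends continuously on $x$.

The distance from $(T_x,\bar\mu_x)$ to $\mathcal K$ tends to zero with $\delta$, uniformly in all the data. Indeed, along any sequence with $\delta\to0$, we may assume that $T_x$ and the at most $\ell+1$ cycles $T_{x_a}$ involved converge to one cycle $T$. Every weak limit of the measures $\|T_{x_a}\|$ dominates $\|T\|$, and so does every convex combination of such limits.

Replace $(T_x,\bar\mu_x)$ by a nearest point $(T,\mu)\in\mathcal K$. Then replace $(T,\mu)$ by $(T',\mu-\|T\|+\|T'\|)$, where $T'$ is a close tame approximation of $T$. Near $Y$, neither replacement is needed.

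After renaming $\delta$, we may therefore assume the following. The cycles $T_x$ are tame and vanish near $Y$. There are measures $\mu_x\ge\|T_x\|$ with $\mu_x(M)\le\Lambda+\delta$, and the map $x\mapsto(T_x,\mu_x)$ is $\delta$-fine.

**Step 2: shifted grids and fillings.** For $1\le i\le N$, let $\mathcal G_i$ be the grid of closed cubes of side $h$ in $\mathbb R^\ell$, translated by $(ih/N)(1,\dots,1)$. Choose continuous functions $\theta_i:X\to[0,1]$ that equal $1$ near the walls of $\mathcal G_i$ and vanish at distance at least $h/(3N)$ from them. Each coordinate of $x$ can be that close to a wall for only one $i$. Thus

$$\text{at most $\ell$ of the numbers $\theta_1(x),\dots,\theta_N(x)$ are nonzero.}\tag{4}$$

Let $\mathcal N$ be the simplicial complex whose vertices are the cubes, from all the grids, that meet $X$. Its simplices are the sets of cubes with a common point in $X$. Each vertex belongs to at most $C$ simplices.

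For each vertex $v$, choose a point of $v\cap X$ and let $(T_v,\mu_v)$ be the pair at that point. Take $h$ so small that the pairs at points of intersecting cubes are $\delta$-close, and that $T_v=0$ for all cubes meeting some neighbourhood of $Y$.

We extend $v\mapsto T_v$ to a chain map $\mathsf T_0$ that sends oriented $i$-simplices of $\mathcal N$ to tame $(k+i)$-currents, of mass at most $C\delta$ when $i\ge1$. On edges, use tame fillings. On triangles, use the isoperimetric inequality; every integral $n$-current is tame. The boundary of a tetrahedron is then sent to an $n$-cycle of small mass, which must be zero. So we may set $\mathsf T_0=0$ in degrees at least $3$. We choose zero fillings whenever all the vertices carry the zero cycle.

**Step 3: patching.** Let $\mathcal A(x)$ be the set of sequences $\alpha=(\alpha_1,\dots,\alpha_N)$ with $x\in\alpha_i\in\mathcal G_i$. We construct tame cycles $T^\alpha$, depending only on $\alpha$, such that for $\alpha,\alpha'\in\mathcal A(x)$,

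$$\mathbf M(T^\alpha)\le\Lambda+C\sqrt\delta,\qquad\mathcal F(T^\alpha-T_x)\le C\delta,\tag{5}$$

$$\operatorname{spt}(T^\alpha-T^{\alpha'})\subset\bigcup_{i:\ \alpha_i\ne\alpha'_i}\bar B_{2r}(z_i).\tag{6}$$

Each vertex $a\in\mathcal G_i$ will be assigned an open ball $B_a$ with centre $z_i$ and radius in $(r,2r)$. On the closed star of $a$, define the cone operator $\mathsf c_a[v_0,\dots,v_j]=[a,v_0,\dots,v_j]$. It satisfies
$$\partial\mathsf c_a+\mathsf c_a\partial=\mathrm{id}-\mathsf e_a,$$
where $\mathsf e_a$ sends every vertex to $a$ and vanishes in positive degrees.

Suppose that $\alpha_1,\dots,\alpha_i$ span a simplex, with $\alpha_l\in\mathcal G_l$, and put $a=\alpha_i$. On the closed star of this simplex, define recursively the chain map

$$\mathsf T_i=\mathsf T_{i-1}-\partial\mathsf h_i-\mathsf h_i\partial,\qquad\mathsf h_i\sigma=(\mathsf T_{i-1}\mathsf c_a\sigma)\llcorner B_a .$$

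It depends only on $\alpha_1,\dots,\alpha_i$. Write $\langle G,\partial B\rangle=\partial(G\llcorner B)-(\partial G)\llcorner B$ for the slice. The cone identity gives

$$\mathsf T_i\sigma=(\mathsf T_{i-1}\sigma)\llcorner(M\setminus B_a)+(\mathsf T_{i-1}\mathsf e_a\sigma)\llcorner B_a-\langle\mathsf T_{i-1}\mathsf c_a\sigma,\partial B_a\rangle.\tag{7}$$

We choose the radii in the order $i=1,\dots,N$. By induction, $\mathsf T_{i-1}$ sends simplices of positive degree to currents of mass at most $C\delta$. For a fixed $a$, there are at most $C$ choices of $(\alpha_1,\dots,\alpha_{i-1})$ and $\sigma$. By the slicing inequality and Fubini's theorem, we can choose one radius for which all the slices in (7) are tame and have mass at most $C\delta$, and for which

$$\mu_a\big(\{\operatorname{dist}(\cdot,\partial B_a)\le2\sqrt\delta\}\big)\le C\sqrt\delta.\tag{8}$$

Formula (7) then continues the induction.

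By (7), in positive degrees $\mathsf T_i$ vanishes on the open set $B_{\alpha_1}\cup\dots\cup B_{\alpha_i}$. For $i=N$ this set is $M$. So $\mathsf T_Nv$ is independent of the vertex $v$, and we call it $T^\alpha$. It differs from $T_v$ by $\partial\sum_i\mathsf h_iv$, which gives the flat estimate in (5).

To prove (6), run both recursions on the simplex formed by all cubes containing $x$. The $i$-th step changes nothing outside $\bar B_{2r}(z_i)$. When $\alpha_i=\alpha_i'$, it applies the same local operations in both recursions. Hence the results agree outside the balls listed in (6).

For the mass estimate, put $\Omega_i=B_{\alpha_i}\setminus\bigcup_{l<i}B_{\alpha_l}$. Iterating (7) gives

$$\mathbf M\Big(T^\alpha-\sum_iT_{\alpha_i}\llcorner\Omega_i\Big)\le C\delta.\tag{9}$$

Let $\Omega^+$ denote the $\sqrt\delta$-neighbourhood of a set $\Omega$. If two measures $\mu,\mu'$ are $\delta$-close, testing with a Lipschitz cutoff gives $\mu(\Omega)\le\mu'(\Omega^+)+C\sqrt\delta$. Applying this twice and using (8),

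$$\mu_{\alpha_i}(\Omega_i)\le\mu_x(\Omega_i)+\sum_l\mu_x\big((\partial B_{\alpha_l})^+\big)+C\sqrt\delta\le\mu_x(\Omega_i)+C\sqrt\delta .$$

Summing over $i$ and using (9) completes the proof of (5). For $x$ near $Y$, all the chains involved vanish, so $T^\alpha=0$.

**Step 4: multiplicity one.** The finitely many cycles $T^\alpha$ are supported in one compact subanalytic set $E$ of dimension at most $k$. Choose a nonempty compact subanalytic set $E'$ of dimension less than $k$ such that $E\setminus E'$ is a $C^2$ $k$-manifold. This manifold has finitely many components. By the constancy theorem, each $T^\alpha$ has constant multiplicity on each of them.

Let $T^\alpha_{[j]}$ be the sum of the components on which $T^\alpha$ has multiplicity at least $j$, each taken once and oriented as in $T^\alpha$. Then $T^\alpha=\sum_{j\ge1}T^\alpha_{[j]}$ is a finite sum, and $\partial T^\alpha_{[j]}$ is supported in $E'$.

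For small vectors $e_j\in\mathbb R^\nu$, put
$$\phi_j(y)=\Pi\big(y+\operatorname{dist}_{\mathbb R^\nu}(y,E')\,e_j\big).$$
These maps are subanalytic and fix $E'$. Their bi-Lipschitz constants tend to $1$ as $e_j\to0$.

For $y\notin E'$, the map $e_j\mapsto\phi_j(y)$ is a submersion into $M$. The set $\bigcup_{l<j}\phi_l(E)$ has volume zero. By Fubini's theorem, we can therefore choose arbitrarily small $e_1,e_2,\dots$ such that the sets $\phi_j(E)$ have pairwise $\mathscr H^k$-null intersections. Put

$$\tilde T^\alpha=\sum_j(\phi_j)_\#T^\alpha_{[j]} .$$

This is a cycle, because every $\phi_j$ fixes $E'$. Its support $\Sigma^\alpha$ is subanalytic, and $\|\tilde T^\alpha\|=\mathscr H^k\llcorner\Sigma^\alpha$. For small $e_j$, (5) still holds. A component on which $T^\alpha$ and $T^{\alpha'}$ differ lies in the set in (6). So (6) holds for the new cycles with $3r$ in place of $2r$.

**Step 5: collapsing.** Let $\chi_0$ be a $C^2$ piecewise polynomial function with $\chi_0=0$ on $(-\infty,0]$, $\chi_0=1$ on $[1,\infty)$, and $0<\chi_0'\le2$ on $(0,1)$. Put
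$$\chi(t)=\chi_0\Big(\frac{\log(t/6r)}{\log(R/6r)}\Big),$$
so that $0\le t\chi'(t)\le\kappa$. For $z\in M$ and $\theta\in[0,1]$, define

$$f_{z,\theta}(\exp_zv)=\exp_z\big((1-\theta+\theta\chi(|v|))\,v\big)\qquad(|v|\le R),$$

and extend by the identity. This map is $C^2$ and subanalytic in all its variables, and it has the following properties.

- It is $(1+2\kappa)$-Lipschitz if $R$ is small, and it moves points by at most $R$.
- It fixes $z$, and it is a diffeomorphism over $M\setminus\{z\}$.
- It is the identity for $\theta=0$, and it sends $\bar B_{6r}(z)$ to $z$ for $\theta=1$.

Define
$$f_x^0=\mathrm{id},\qquad f_x^i=f_{f_x^{i-1}(z_i),\,\theta_i(x)}\circ f_x^{i-1},\qquad f_x=f_x^N .$$
The maps $f_x$ depend continuously on $x$ in $C^2$. By (4), each $f_x^i$ has Lipschitz constant at most $(1+2\kappa)^\ell\le2$ and moves points by at most $\ell R$. Hence $f_x$ is constant on $\bar B_{3r}(z_i)$ whenever $\theta_i(x)=1$. By induction on $i$, it is a $C^2$ diffeomorphism over the complement of $O_x=\{f_x(z_1),\dots,f_x(z_N)\}$. Set

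$$\Psi(x)=(f_x)_\#\tilde T^\alpha,\qquad S_x=f_x(\Sigma^\alpha)\cup O_x,\qquad\alpha\in\mathcal A(x).$$

These do not depend on $\alpha$. Indeed, if $\alpha_i\ne\alpha_i'$, then $x$ lies on a wall of $\mathcal G_i$, so $\theta_i(x)=1$. Thus $f_x$ maps the support of $\tilde T^\alpha-\tilde T^{\alpha'}$ into the finite set $O_x$. Since $k\ge1$, the pushforward of this difference is zero.

For $x'$ near $x$ we have $\mathcal A(x')\subset\mathcal A(x)$, and $\theta_i(x')=1$ whenever $x$ lies on a wall of $\mathcal G_i$. So a single $\alpha$ computes $\Psi$ and $S$ on a neighbourhood of $x$. The homotopy formula now shows that $\Psi$ is flat-continuous, and that

$$\mathbf M(\Psi(x))\le(1+2\kappa)^{\ell k}(\Lambda+C\sqrt\delta),\qquad\mathcal F(\Psi(x)-T_x)\le C_M\,\ell R\,(\Lambda+C\sqrt\delta)+C\delta,$$

where $C_M$ depends only on $M$. Our choice of constants gives the required bounds. Near $Y$ we have $\Psi=0$ and $S_x=O_x$.

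**Step 6: regularity.** Property (R1) holds because $f_x$ is injective over $M\setminus O_x$ and is continuous in $x$.

The set $\Sigma^\alpha$ is a $C^2$ submanifold outside a compact subanalytic set $\Sigma'$ of dimension less than $k$. Property (R3) follows from the inverse function theorem, with $S'_x=O_x\cup f_x(\Sigma')$.

For (R2), observe that the sets $S_x$ have dimension at most $k$. They are fibres of finitely many compact subanalytic families parametrised by $(\theta_1,\dots,\theta_N)\in[0,1]^N$. By uniform finiteness, the number of components of the intersection of $S_x$ with an affine subspace of $\mathbb R^\nu$ is bounded independently of $x$ and of the subspace.

A standard count (compare [YC]) now shows that $S_x\cap B_\rho$ is covered by $C(\rho/t)^k$ cubes of side $t$, for $t\le\rho$. Take a generic grid of side $t$, so that its planes of codimension greater than $k$ miss $S_x$. If $S_x$ meets a cube, take a face of least dimension that it meets. The interior of this face contains a whole component of the intersection of $S_x$ with the plane of the face. Only $C(\rho/t)^k$ grid planes of codimension at most $k$ pass near the ball, which proves the count. Both inequalities in (R2) follow. ∎

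**Corollary 5.** *For cubical pairs, $\mathbf W(\tau)=\mathbf W^*(\tau)$.*

*Proof.* Let $\Lambda>\mathbf W^*(\tau)$. Take an admissible discrete map $\phi$ of very small fineness, with masses at most $\Lambda$. Let $T_x$ be its value at a vertex of the smallest cell containing $x$. Proposition 4 gives a map $\Psi$ with masses at most $\Lambda+\eta$, uniformly close to the Almgren extension of $\phi$. By Lemma 2, $\Psi$ has type $\tau$. Hence $\mathbf W\le\mathbf W^*$.

Conversely, Proposition 4 and Lemma 2 show that $\mathbf W(\tau)$ can be computed with regular families $\Psi$ that vanish near $Y$. For such a family, $x\mapsto\|\Psi(x)\|$ is weakly continuous by (R1)–(R3). We may therefore run Steps 2 and 3 on $(\Psi(x),\|\Psi(x)\|)$, with any small $r$ and then with $\delta$ as small as we like. Tameness plays no role here.

By (4), the union in (6) has at most $\ell$ balls. Each of them meets at most $C_M$ of the sets $\Omega_i$. So (9) and (R2) give
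$$\mathbf M(T^\alpha-T^{\alpha'})\le C_\Psi\,\ell r^k+C\delta\qquad\text{for }\alpha,\alpha'\in\mathcal A(x),$$
with $C_\Psi$ independent of $r$.

On the vertices of a fine subdivision, put $\phi(x)=T^{\alpha(x)}$ for some $\alpha(x)\in\mathcal A(x)$. By the Lebesgue number lemma, the sequences chosen at adjacent vertices lie in a common $\mathcal A(x)$. So $\phi$ has arbitrarily small fineness in mass, and it vanishes on $Y$. By (5), its masses are at most $\sup\mathbf M\circ\Psi+C\sqrt\delta$. Its Almgren extension is uniformly close to $\Psi$, so it has type $\tau$. Hence $\mathbf W^*\le\mathbf W$. ∎

## 5. Recovery families

Let $\Psi$ be regular and let $\Lambda=\sup_X\mathbf M\circ\Psi$. Define

$$a_x=K(2\pi\Psi(x)-F_0),\qquad\Xi_x=\max\big(1,\varrho_x^2|a_x|^2\big).$$

**Lemma 6.** *The functions $\Xi_x$ are uniformly bounded. For every bounded Borel function $e\ge0$ on $[0,\infty)$ with bounded support,*

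$$\limsup_{t\to0}\ \sup_{x\in X}\ \frac1{t^2}\int_Me(\varrho_x/t)\,\Xi_x\ \le\ 2\pi\Lambda\int_0^\infty e(\rho)\,\rho\,d\rho .\tag{10}$$

*Proof.* Use the kernel bound and (R2), and sum over dyadic annuli. This shows that the part of $\Psi(x)$ outside $B_\rho(y)$ contributes at most

$$C\sum_{i\ge0}(2^i\rho)^{1-n+k}\le C/\rho\tag{11}$$

to $|a_x(y)|$. The form $KF_0$ is bounded. Taking $\rho=\varrho_x(y)$ proves that $\Xi_x\le C$.

Next suppose that $x_i\to x$, that $y_i\to z\in S_x\setminus S'_x$, and that $\rho_i:=\varrho_{x_i}(y_i)>0$. We claim that

$$\rho_i|a_{x_i}(y_i)|\to1.\tag{12}$$

Rescale by $1/\rho_i$ in normal coordinates at $y_i$. By (R1), (R3) and the constancy theorem, a subsequence of the rescaled cycles converges locally, as $C^1$ graphs, to an oriented $k$-plane. This plane has multiplicity one and lies at distance one from the origin. The rescaled kernel converges to the Euclidean kernel. By (11), the region outside a rescaled ball of radius $R$ contributes at most $C/R$. So $\rho_ia_{x_i}(y_i)$ converges to $2\pi$ times the Euclidean field of the plane. This is the angle form around the plane, which has norm one at distance one. This proves (12).

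To prove (10), it suffices to consider sequences $x_i\to x$ and $t_i\to0$. Given $\eta>0$, cover $S'_x$ by finitely many open balls whose radii satisfy $\sum r_l^k<\eta$. By (R2), these balls contribute at most $C\eta$ to the left side of (10) for large $i$.

The remaining points at which the integrand is nonzero accumulate only on a compact subset of $S_x\setminus S'_x$. At these points $\Xi_{x_i}\to1$ uniformly, by (12). Near that compact set, the $S_{x_i}$ are submanifolds with uniform $C^2$ bounds. Their normal exponential maps therefore have Jacobian $1+o(1)$ at distance $O(t_i)$. By the area formula, the remaining contribution is at most
$$(1+o(1))\,\mathscr H^k(S_{x_i})\cdot2\pi\int_0^\infty e(\rho)\rho\,d\rho.$$
Now let $\eta\to0$. ∎

**Proposition 7.** *Let $\Psi$ be a regular family of type $\tau$ that behaves near $Y$ as in Proposition 4. Then $\limsup_{\varepsilon\to0}c^\bullet_\varepsilon(\tau)\le\Lambda$ for $\bullet\in\{\rm sd,mag\}$, even if only $C^\infty$-continuous families are allowed. In the setting of Theorem C, also $\limsup_{\varepsilon\to0}c^{\rm GL}_\varepsilon\le\Lambda$.*

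*Proof.* Let $w:P\to\mathcal H$ be an equivariant lift of $\Psi$ with $w\circ s=1$. By (1), $j(w_p)=a_x+\xi(w_p)$.

Away from $S_x$, the form $a_x$ depends continuously on $x$ in $C^\infty_{\rm loc}$, because the kernel of $K$ is smooth off the diagonal. The same holds for $w_p$, by (1) and Lemma 1(c). The functions $\varrho_x$ depend continuously on $x$ in $C^0$ and satisfy $|\nabla\varrho_x|=1$ almost everywhere. So they depend continuously on $x$ in $W^{1,t}$ for every finite $t$.

Choose a continuous $\zeta:X\to[0,1]$ that equals $1$ on $Y$ and is supported in the interior of the neighbourhood from Proposition 4. Put $\rho=(\varrho_x+\zeta(x))/\varepsilon$.

**The self-dual energy.** For profiles $f,\beta$ on $[0,\infty)$, put

$$e=f'^2+\frac{f^2\beta^2}{\rho^2}+\frac{\beta'^2}{\rho^2}+\frac{(1-f^2)^2}4.$$

The degree-one planar vortex [JT] solves $f'=f\beta/\rho$ and $-\beta'=\rho(1-f^2)/2$. Near zero it satisfies $f=O(\rho)$ and $1-\beta=O(\rho^2)$. At infinity, $(f,\beta)\to(1,0)$ exponentially. For this vortex $\rho e=-(\beta(1-f^2))'$, so $\int e\rho\,d\rho=1$.

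Given $\eta>0$, cutting off produces smooth profiles with values in $[0,1]$ and $\int e\rho\,d\rho\le1+\eta$. They satisfy $(f,\beta)=(0,1)$ near zero and $(f,\beta)=(1,0)$ for large $\rho$. Following the single-cycle construction of [PPS], define

$$u_p=f(\rho)\,w_p,\qquad A_p=\xi(w_p)+(1-\beta(\rho))\,a_x .$$

This family is equivariant, since $\xi(\gamma w)=\xi(w)+j(\gamma)$. It is continuous in $W^{1,t}$ for every finite $t$. For small $\varepsilon$ it equals $(1,0)$ on $s(Y)$. Since $da_x=-F_0$ away from $S_x$,

$$|D_Au|^2=\varepsilon^{-2}f'^2+f^2\beta^2|a_x|^2,\qquad F_A=\beta F_0-\varepsilon^{-1}\beta'\,d\varrho_x\wedge a_x .$$

If $\zeta(x)=0$, the integrand of $2\pi\mathcal E^{\rm sd}_\varepsilon$ is therefore at most
$$(1+\eta)\,\varepsilon^{-2}e(\varrho_x/\varepsilon)\,\Xi_x+C_\eta\varepsilon^2 .$$
If $\zeta(x)>0$, then $F_0=0$, $a_x=0$ and $S_x$ has boundedly many points, so the energy is $O(\varepsilon^{n-2})$. By (10),
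$$\limsup_{\varepsilon\to0}\sup_P\mathcal E^{\rm sd}_\varepsilon(u_p,A_p)\le(1+\eta)^2\Lambda.$$

**The logarithmic energies.** Keep $u_p$ and take $A_p=\xi(w_p)$. Then $F_A=F_0$ and $|D_Au|^2=\varepsilon^{-2}f'^2+f^2|a_x|^2$. Parameters with $\zeta(x)>0$ are handled as before. For the others, (R2) and the bound $|a_x|\le C/\varrho_x$ give

$$\pi|\log\varepsilon|\,\mathcal E^{\rm mag}_\varepsilon(u_p,A_p)\le C+\frac12\int_{\{\varrho_x>\varepsilon\}}|a_x|^2 .$$

Apply (10) with $e(\rho)=\rho^{-2}\mathbf 1_{[1,2]}(\rho)$. Uniformly in $x$, as $t\to0$,
$$\int_{\{t\le\varrho_x\le2t\}}|a_x|^2\le2\pi\Lambda\log2+o(1).$$
Summing over dyadic values of $t$ gives $\sup_P\mathcal E^{\rm mag}_\varepsilon\le\Lambda+o(1)$.

For Theorem C, restrict $p\mapsto u_p$ to $Q$. Over $Y$ it equals $u_Y$, because $w\circ s=1$. Since $Q$ is compact, $\xi(w_p)$ is bounded on $Q$. Replacing $A_p$ by $0$ therefore changes the normalised energy by $O(|\log\varepsilon|^{-1/2})$.

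**Smoothing.** Fix $\varepsilon$. Cover $X$ by finitely many open sets carrying sections of $P$ that agree with $s$ over $Y$. Along each section, apply the heat semigroups of $D_0^*D_0$ and of the Hodge Laplacian for a short time, and extend equivariantly. Combine the results with a partition of unity on $X$.

Because $\Gamma$ acts affinely, the new family is equivariant. It is continuous in $C^\infty$ and equals $(1,0)$ on $s(Y)$. As the time tends to zero, it converges to the original family in $W^{1,2n}$, uniformly on compact subsets of $P$. The energies are continuous in that norm, so the bounds persist. ∎

## 6. Proof of the theorems

**Upper bounds.** Let $\Phi$ have type $\tau$ and masses at most $\Lambda$. It is $\delta$-fine for every $\delta$. For small $\eta$, Proposition 4 and Lemma 2 give a regular family of type $\tau$ with masses at most $\Lambda+\eta$. By Proposition 7, the upper limits in Theorems A and C are at most $\mathbf W(\tau)$. Taking the infimum over types gives the upper bound in Theorem B.

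**Lower bounds.** These follow from a statement that is uniform in the parameter space.

**Claim.** *Given $\ell,\Lambda,\eta$, there is $\varepsilon_0>0$ with the following property. Let $\varepsilon<\varepsilon_0$, and let $\tau$ be a type with $X\subset\mathbb R^\ell$. Let $U=(u,A):P\to\mathcal C$ be continuous and equivariant, with $u\circ s=1$ and $\mathcal E^\bullet_\varepsilon\circ U\le\Lambda$. Then $\mathbf W(\tau)\le\Lambda+\eta$.*

We may assume that $\eta$ is small. Let $\delta$ be given by Proposition 4. The set $\{T\in\mathcal Z:\mathbf M(T)\le\Lambda\}$ is flat-compact and embeds continuously in $W^{-1,q}$. So there is $\delta'\in(0,c_0/2)$ such that any two of its elements at $W^{-1,q}$-distance less than $3\delta'$ are at flat distance less than $\delta$. Take $\varepsilon_0$ from Lemma 3, applied with $\Lambda$ and $\delta'$.

For each $x$, apply Lemma 3 at one point of the fibre $P_x$, and put $T_x=Jw$. For $x\in Y$, use the point $s(x)$ and $w=1$, so that $T_x=0$. By equivariance, for every $p\in P$,

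$$\operatorname{dist}\big(\Theta(U(p)),J^{-1}(T_x)\big)<\delta',\qquad\|\hat J(U(p))-T_x\|_{W^{-1,q}}<\delta' .$$

The map $\hat J\circ U$ descends to a uniformly continuous map on $X$. Hence $x\mapsto T_x$ is $\delta$-fine. Proposition 4 gives a continuous $\Psi:(X,Y)\to(\mathcal Z,0)$ with masses at most $\Lambda+\eta$ and $\mathcal F(\Psi(x)-T_x)\le\eta$. By Lemma 1(b),

$$\operatorname{dist}\big(\Theta(U(p)),J^{-1}\Psi(x)\big)<\delta'+C\sqrt\eta<c_0 .$$

Lemma 2, applied to $\Theta\circ U$, shows that $\Psi$ has type $\tau$. This proves the claim.

*Theorem A.* The claim gives $\liminf_{\varepsilon\to0}c^\bullet_\varepsilon(\tau)\ge\mathbf W(\tau)$. The lower bound holds for $W^{1,2}$ families and the upper bound is attained with $C^\infty$ families, so every intermediate topology gives the same limit. The equality $\mathbf W=\mathbf W^*$ is Corollary 5.

*Theorem B.* Restricting a family to the $2m$-skeleton of $X$ preserves the condition $\lambda^m\ne0$ and does not increase the supremum of the energy. This skeleton embeds in $\mathbb R^{4m+1}$. So the claim, with $\ell=4m+1$, applies to all competitors at once. It gives $\liminf_{\varepsilon\to0}c^\bullet_{\varepsilon,m}\ge\omega_m$.

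*Theorem C.* Extend a competitor $u:Q\to W^{1,2}(M;L)$ to $P$ by $U(\gamma p)=\gamma\cdot(u_p,0)$. The first component of $U\circ s$ is $1$, and
$$\mathcal E^{\rm mag}_\varepsilon(U(\gamma p))=\mathcal E^{\rm GL}_\varepsilon(u_p)+\frac{\|F_0\|_{L^2}^2}{2\pi|\log\varepsilon|}.$$
The claim gives $\liminf_{\varepsilon\to0}c^{\rm GL}_\varepsilon\ge\mathbf W(\tau)$. ∎

## References

- [ABO1] G. Alberti, S. Baldo, G. Orlandi, *Functions with prescribed singularities*, J. Eur. Math. Soc. 5 (2003).
- [ABO2] G. Alberti, S. Baldo, G. Orlandi, *Variational convergence for functionals of Ginzburg–Landau type*, Indiana Univ. Math. J. 54 (2005).
- [Al] F. J. Almgren, *The homotopy groups of the integral cycle groups*, Topology 1 (1962).
- [CDO] G. Canevari, F. L. Dipasquale, G. Orlandi, *The Yang–Mills–Higgs functional on complex line bundles: Γ-convergence and the London equation*, arXiv:2206.03327.
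- [De] A. Dey, *A comparison of the Almgren–Pitts and the Allen–Cahn min-max theory*, Geom. Funct. Anal. 32 (2022).
- [DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).
- [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [GG] P. Gaspar, M. Guaraco, *The Allen–Cahn equation on closed manifolds*, Calc. Var. PDE 57 (2018).
- [GL] L. Guth, Y. Liokumovich, *Parametric inequalities and Weyl law for the volume spectrum*, arXiv:2202.11805.
- [Gu] M. Guaraco, *Min-max for phase transitions and the existence of embedded minimal hypersurfaces*, J. Differential Geom. 108 (2018).
- [JS] R. Jerrard, H. M. Soner, *The Jacobian and the Ginzburg–Landau energy*, Calc. Var. PDE 14 (2002).
- [JT] A. Jaffe, C. Taubes, *Vortices and Monopoles*, Birkhäuser, 1980.
- [Pi] J. Pitts, *Existence and Regularity of Minimal Surfaces on Riemannian Manifolds*, Princeton, 1981.
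- [PPS] D. Parise, A. Pigati, D. Stern, *Convergence of the self-dual U(1)-Yang–Mills–Higgs energies to the (n−2)-area functional*, Comm. Pure Appl. Math. 77 (2024); arXiv:2103.14615.
- [PS] A. Pigati, D. Stern, *Minimal submanifolds from the abelian Higgs model*, Invent. Math. 223 (2021).
- [Sh] T. Shibata, *Symplectic capacities and Weyl laws from Abelian–Higgs min–max theory*, arXiv:2610.34062.
- [St1] D. Stern, *Energy concentration for min-max solutions of the Ginzburg–Landau equations on manifolds with $b_1(M)\ne0$*, arXiv:1704.00712.
- [St2] D. Stern, *Mountain pass energies between homotopy classes of maps*, arXiv:1809.03361.
- [St3] D. Stern, *Existence and limiting behavior of min-max solutions of the Ginzburg–Landau equations on compact manifolds*, J. Differential Geom. 118 (2021).
- [Wu] X. Wu, *Weyl law for the p-width of k-cycles*, arXiv:2612.08553.
- [YC] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
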